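\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\eps{\epsilon}\def\ii{\mathrm{i}}
\def\ba{\mathbf{a}}\def\bb{\mathbf{b}}\def\be{\mathbf{e}}\def\bg{\mathbf{g}}
\def\bu{\mathbf{u}}\def\bv{\mathbf{v}}\def\bw{\mathbf{w}}
\def\bx{\mathbf{x}}\def\by{\mathbf{y}}\def\bz{\mathbf{z}}\def\bone{\mathbf{1}}
\def\balpha{{\boldsymbol\alpha}}\def\bkappa{{\boldsymbol\kappa}}\def\bsigma{{\boldsymbol\sigma}}
\def\cU{\mathcal{U}}\def\cH{\mathcal{H}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cpc}{Cap}

\title{Higher Order Capacity Inequalities and\\ Applications in Deterministic Counting}
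\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p,q$ be real stable polynomials of degree $d$ with nonnegative coefficients. Anari and Oveis Gharan showed that an optimization problem over the values of $p$ and $q$ determines $q(\partial\bz)p(\bz)|_{\bz=0}$ up to a factor of $e^d$.

We prove a sequence of such inequalities. The $k$-th one uses derivatives of order at most $k$ and loses a factor of only $e^{19d/k}$. For every fixed $\eps>0$ this leads to a deterministic polynomial time $e^{\eps d}$ approximation that needs only evaluation oracles. It applies to mixed discriminants, products of determinantal point processes, and common bases of regular matroids. For the permanent of a nonnegative $n\times n$ matrix we obtain the factor $e^{n/\log n}$ in deterministic polynomial time, improving the factor $\exp(O(n(\log\log n)^2/\log n))$ of Kudria, Luo, and Majid.
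\end{abstract}

\section{Introduction}
Let $p,q\in\R[z_1,\dots,z_n]$ be polynomials with nonnegative coefficients that are easy to evaluate but may have exponentially many monomials. Writing $C_p(\bkappa)$ for the coefficient of $\bz^\bkappa$ in $p$, we would like to estimate
\[
Z=Z(p,q):=q(\partial\bz)p(\bz)|_{\bz=0}=\sum_{\bkappa\in\Z_+^n}\bkappa!\,C_p(\bkappa)C_q(\bkappa).
\]
Several counting problems have this form.

\paragraph{Permanents and mixed discriminants:} Take $q=z_1\cdots z_n$. If $p=\prod_i\sum_jA_{ij}z_j$ for a nonnegative matrix $A$, then $Z=\per(A)$. If $p=\det(\sum_iz_iA_i)$ for $n\times n$ PSD matrices $A_i$, then $Z$ is their mixed discriminant.

\paragraph{Products of determinants:} If the coefficients of $p$ and $q$ are the $d\times d$ principal minors of PSD matrices $L$ and $L'$, then $Z=\sum_{|S|=d}\det(L_{S,S})\det(L'_{S,S})$. The number of common bases of two regular matroids is a special case.

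\medskip
All of these polynomials are \emph{real stable}: they do not vanish when every variable has positive imaginary part. Extending Gurvits's inequality \cite{Gur06}, Anari and Oveis Gharan \cite[Theorem 1.1]{AO17} proved a two-sided bound on $Z$ for real stable $p,q$. In the $d$-homogeneous case it reads
\begin{equation}\label{eq:AO}
e^{-d}\cpc(p,q)\le Z\le\cpc(p,q),\qquad
\cpc(p,q):=\sup_{\balpha\ge0}\,\inf_{\by,\bz>0}\frac{p(\by)q(\bz)}{(\by\bz/\balpha)^\balpha}.
\end{equation}
They deduced a deterministic $e^{d+\eps}$ approximation algorithm. Related bounds, also with exponential gaps, appear in \cite{SV17,GL21,AOV21}.

The base $e$ in \eqref{eq:AO} cannot be lowered. The upper bound is attained by $p=q=z_1\cdots z_d$, while $p=q=z_1^d$ has $Z=d!$ and $\cpc=d^d$. In this paper we show that the base can be brought arbitrarily close to $1$ by correcting the objective with derivatives of bounded order.

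\subsection{Our Contributions}
Let $p,q$ be nonzero and $d$-homogeneous, with $d\ge1$. For $\by,\bz>0$ define $m_j$, $G_\eta$ and $\lambda_1,\dots,\lambda_d$ by
\begin{equation}\label{eq:G}
m_j(\by,\bz):=\sum_{|\bkappa|=j}\frac{\partial^\bkappa p(\by)\,\partial^\bkappa q(\bz)}{\bkappa!},\qquad
G_\eta(\by,\bz):=\sum_{j=0}^d\eta^{d-j}m_j=m_0\prod_{a=1}^d(\eta+\lambda_a).
\end{equation}
Then $m_0=p(\by)q(\bz)$ and $m_d=Z$, so $Z=p(\by)q(\bz)\prod_a\lambda_a$. The $\lambda_a$ are hard to compute. However, by Newton's identities, the power sum $s_j:=\sum_a\lambda_a^j$ is an explicit polynomial in $m_1/m_0,\dots,m_j/m_0$. We therefore replace $\log\lambda_a$ by a polynomial in $\lambda_a$. Let $\phi_k$ (the Fej\'er kernel) and $L_k$ be the polynomials of degree $k-1$ given by
\[
\phi_k(8\sin^2\theta)=\frac{\sin^2k\theta}{k^2\sin^2\theta},\qquad
L_k(\lambda)=\log8-\int_\lambda^8\frac{1-\phi_k(t)}{t}\,dt.
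\]
Our objective and feasible region are
\[
E_k(\by,\bz):=p(\by)q(\bz)\exp\sum_{a=1}^dL_k(\lambda_a),\qquad
\Omega:=\{(\by,\bz)>0:\nabla\log p(\by)\le\bz,\ \nabla\log q(\bz)\le\by\}.
\]
They involve only derivatives of $p$ at $\by$ and of $q$ at $\bz$ of order at most $k$. Put $\cpc_k(p,q):=\inf_\Omega E_k$.

\begin{theorem}\label{thm:main}
Let $p,q$ be nonzero $d$-homogeneous real stable polynomials with nonnegative coefficients. For every integer $k\ge1$,
\begin{equation}\label{eq:main}
e^{-19d/k}\cpc_k(p,q)\le q(\partial\bz)p(\bz)|_{\bz=0}\le\cpc_k(p,q).
\end{equation}
\end{theorem}

Homogeneity is not a restriction. In general $Z(p,q)=p(0)q(0)+\sum_{j\ge1}Z(p_j,q_j)$, where the homogeneous components $p_j,q_j$ are again real stable. Summing \eqref{eq:main} over them gives the same gap with $d=\min\{\deg p,\deg q\}$. The exponent $d/k$ has the right order for $\cpc_k$; see the end of Section~\ref{sec:lower}.

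We do not know a convex formulation of $\cpc_k$, but we can still find points at which $E_k$ is close to $Z$. Following \cite{AO17}, let $\ip p$ be the sum of $n$, $\deg p$, and the absolute values of the logarithms of the smallest and largest nonzero coefficients of $p$. Our algorithms are given upper bounds on $\ip p$ and $\ip q$, and we assume $n\ge2$.

\begin{theorem}\label{thm:counting}
Let $p,q$ be real stable polynomials with nonnegative coefficients, given by evaluation oracles, and let $d=\min\{\deg p,\deg q\}$. For $0<\eps\le1$, a deterministic algorithm finds $\hat Z$ with $Z\le\hat Z\le e^{\eps d}Z$ using $n^{O(1/\eps)}\poly(\ip p+\ip q)$ oracle calls and arithmetic operations.
\end{theorem}

For the permanent, the accuracy can be moved out of the exponent of $n$.

\begin{theorem}\label{thm:permanent}
Given a nonnegative rational $n\times n$ matrix $A$ of bit length $b$ and an integer $k\ge1$, a deterministic algorithm finds $\hat Z$ with $\per(A)\le\hat Z\le e^{n/k}\per(A)$ in time $2^{O(k)}\poly(b)$. In particular, the factor $e^{n/\log n}$ is achievable in polynomial time.
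\end{theorem}

The closest earlier results concern the permanent. Anari \cite{Ana26} and Narang and Perkins \cite{NP26} improved on the factor $2^{n/2}$ of the Bethe approximation. Dong and Jain \cite{DJ26} then obtained $(1+\eps)^n$, and Kudria, Luo, and Majid \cite{KLM26} independently obtained $\exp(O(n(\log\log n)^2/\log n))$. The latter algorithm needs time $2^{O(k\log^2k)}\poly(b)$ for the factor $e^{n/k}$. The former is strongly polynomial, which ours is not. For general stable pairs, and even for mixed discriminants, we know of no earlier deterministic polynomial time algorithm whose base is arbitrarily close to $1$. With randomness much more is possible. Chen and Liu \cite{CL26} give an FPRAS that covers multilinear stable pairs and mixed discriminants; for common bases see also \cite{Ope26}.

We borrow the overall plan of \cite{DJ26,KLM26}, which builds on \cite{GK10,Csi17}: relax perfect matchings to all matchings, and rescale until the relaxation is both accurate and computable. Here $G_\eta$ plays the role of the matching polynomial. Estimating a real rooted polynomial from its first coefficients is Barvinok's method \cite{Bar18}, also used in \cite{DJ26}. The new difficulty is that there is no underlying graph with which to control the error during optimization. We resolve it in Lemma~\ref{lem:surrogate}, which bounds the error in a first derivative by the corresponding second derivative.

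\paragraph{Structure of the paper.} Section~\ref{sec:prelim} collects the facts we need about stable polynomials. Section~\ref{sec:applications} proves Theorems~\ref{thm:counting} and~\ref{thm:permanent}. The two sides of \eqref{eq:main} are proved in Sections~\ref{sec:lower} and~\ref{sec:upper}, which do not depend on Section~\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}
Products, quotients, exponentials, logarithms and inequalities of vectors are coordinatewise. We write $\by^\balpha=\prod_iy_i^{\alpha_i}$ and $|\bv|=\sum_iv_i$. The indicator vector of $S\subseteq[n]$ is $\bone_S$, and $\partial_\bv$ is the derivative in direction $\bv$. Unless stated otherwise, $p,q$ are as in Theorem~\ref{thm:main}.

\subsection{Stable Polynomials}
We count the zero polynomial as stable. A polynomial $F(\by,\bz)$ is \emph{bistable} if $F(\by,-\bz)$ is real stable. The following properties are standard; see \cite{BBL09,BB10} and \cite[Section 2]{AO17}.

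\begin{fact}\label{fact:closure}
Real stability is preserved by products, by substituting for a variable a real constant plus a nonnegative linear form, by the operators $1-c\,\partial_i\partial_j$ with $c\ge0$, and by limits of bounded degree. If $F\ne0$ is real stable with nonnegative coefficients, then its homogeneous components are real stable and $\log F$ is concave on the positive orthant.
\end{fact}

We also use the following consequence of the Helton--Vinnikov theorem.

\begin{theorem}[Borcea and Br\"and\'en \cite{BB10}]\label{thm:HV}
A real stable polynomial of degree $N\ge1$ in two variables $s,t$ equals $\pm\det(sA+tB+C)$ for some real symmetric $N\times N$ matrices with $A,B\succeq0$.
\end{theorem}
Since the top degree part $\pm\det(sA+tB)$ is not identically zero, we always have $A+B\succ0$. The next lemma is a small extension of a lemma in \cite{MSS15}.

\begin{lemma}\label{lem:signs}
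Let $F$ be real stable, and suppose that its top degree part does not vanish at some $\be>0$. Suppose $F(\bx+t\be)>0$ for all $t\ge0$, and let $\ell=\log F$. Then for all $\ba,\bb\ge0$, at the point $\bx$,
\[
\partial_\ba\ell\ge0,\qquad\partial_\ba\partial_\bb\ell\le0,\qquad
0\le\partial_\ba^2\partial_\bb\ell\le-2(\partial_\ba\ell)(\partial_\ba\partial_\bb\ell).
\]
In particular, this holds at every $\bx>0$ if $F\neq0$ has nonnegative coefficients.
\end{lemma}
\begin{proof}
If $M\succ0$ and $\det(C+sM)\ne0$ for all $s\ge0$, then $C\succ0$. For $\bv\ge0$, apply Theorem~\ref{thm:HV} to $F(\bx+s\be+t\bv)$. The coefficient of $s^{\deg F}$ is nonzero, so $A\succ0$, and hence $C\succ0$. Thus $F(\bx+\bv)>0$ for all $\bv\ge0$.

Now apply Theorem~\ref{thm:HV} to $F(\bx+s\ba+t\bb)$, which we may assume is not constant. Taking $M=A+B$ gives $C\succ0$. After a congruence the polynomial is $F(\bx)\det(I+sA+tB)$. The three derivatives are then $\tr A$, $-\tr AB$ and $2\tr A^2B$, and $0\preceq A^2\preceq(\tr A)A$.
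\end{proof}

\subsection{Capacity and Convexity}
We use two results of Anari and Oveis Gharan, numbered as in the arXiv version of \cite{AO17}. The second is stated there for polynomials supported on jump systems, which include all stable polynomials.

\begin{theorem}[{\cite[Theorem 4.1]{AO17}}]\label{thm:bistable}
If $F(\by,\bz)$ is bistable with nonnegative coefficients and $\balpha\ge0$, then
$\inf_{\by,\bz>0}F(\by,\bz)/(\by\bz/\balpha)^\balpha\le e^{|\balpha|}\sum_\bkappa\bkappa!\,C_F(\bkappa,\bkappa)$.
\end{theorem}

\begin{lemma}[{\cite[Lemma 3.4]{AO17}}]\label{lem:box}
Let $h$ be real stable with nonnegative coefficients, let $C_h(\balpha)>0$, and let $0<\eps\le1$. For some $R=\poly(\ip h+\log(1/\eps))$, restricting $\inf_{\by>0}h(\by)/\by^\balpha$ to $\|\log\by\|_\infty\le R$ increases it by a factor of at most $1+\eps$.
\end{lemma}

\begin{theorem}[Sion \cite{Sio58}]\label{thm:sion}
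Let $X$ be compact and convex and let $Y$ be convex. If $f:X\times Y\to\R$ is continuous, quasi-concave in $x$ and quasi-convex in $y$, then $\sup_x\inf_yf=\inf_y\sup_xf$.
\end{theorem}
When applying Theorem~\ref{thm:sion}, we use that a positive combination of exponentials of linear functions is log-convex.

\subsection{The Polynomials \texorpdfstring{$G_\eta$ and $L_k$}{G and L}}
Let $D=\sum_i\partial_{y_i}\partial_{z_i}$, so that $m_j=D^jm_0/j!$. Since $m_j$ is homogeneous of degree $d-j$ in each of $\by$ and $\bz$,
\begin{equation}\label{eq:scale}
G_\eta(a\by,b\bz)=G_{ab\eta}(\by,\bz).
\end{equation}

\begin{lemma}\label{lem:G}
For $t\ge0$ the polynomial $H_t:=e^{-tD}m_0=\sum_j(-t)^jm_j$ is real stable. For $\eta>0$ the polynomial $G_\eta$ is bistable. For $\eta>0$ and $\bu>0$ the polynomial $h_\bu(\by):=\by^{d\bone}G_\eta(\by,\bu/\by)$ is real stable with nonnegative coefficients. For $\by,\bz>0$ the numbers $\lambda_a$ are real and nonnegative.
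\end{lemma}
\begin{proof}
We have $H_t=\lim_N\prod_i(1-\frac tN\partial_{y_i}\partial_{z_i})^Nm_0$ and $G_\eta(\by,-\bz)=(-\eta)^dH_{1/\eta}(\by,\bz)$. The map $y_i\mapsto-u_i/y_i$ preserves the upper half plane, so $h_\bu$ is stable. Finally, $x\mapsto G_x(\by,\bz)=G_1(x\by,\bz)$ is real stable with nonnegative coefficients, so its roots $-\lambda_a$ lie in $(-\infty,0]$.
\end{proof}

\begin{lemma}\label{lem:L}
For $0\le\lambda\le8$ we have $\lambda\le e^{L_k(\lambda)}\le\lambda+22/k^2$.
\end{lemma}
\begin{proof}
By continuity assume $\lambda>0$, and put $a=8/k^2$. We have $L_k(\lambda)=\log\lambda+\int_\lambda^8\phi_k(t)\,dt/t$ and $0\le\phi_k(t)\le\min\{1,a/t\}$. This gives the first inequality. If $\lambda\ge a$, then $e^{L_k(\lambda)}\le\lambda e^{a/\lambda}\le\lambda+ea$. If $\lambda<a$, the integral is at most $\log(a/\lambda)+1$, so $e^{L_k(\lambda)}\le ea$. Finally, $8e<22$.
\end{proof}

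Theorem~\ref{thm:roots} will show that all $\lambda_a\le8$ on $\Omega$. Together with Lemmas~\ref{lem:G} and~\ref{lem:L}, this gives
\begin{equation}\label{eq:sandwich}
Z\le E_k(\by,\bz)\le G_{22/k^2}(\by,\bz)\qquad\text{for all }(\by,\bz)\in\Omega.
\end{equation}

\section{Applications}\label{sec:applications}
In this section $k\ge3$ is odd, $\eta=32/k^2$ and $K=30k$. We use the coordinates $\bw=\log\by$ and $\bu=\by\bz$, and put
\[
f_\bu(\bw):=\log G_\eta(e^\bw,\bu e^{-\bw}).
\]
Gradients are taken in $\bw$ with $\bu$ fixed, and $\partial_S$ is the derivative in direction $\bone_S$. We call a vector $\bg$ \emph{accurate} at $(\by,\bz)$ if
\begin{equation}\label{eq:accurate}
|\ip{\bg,\bone_S}-\partial_Sf_\bu(\bw)|\le\tfrac13\,\partial_S^2f_\bu(\bw)\qquad\text{for all }S\subseteq[n].
\end{equation}
Both algorithms rest on the next two lemmas, which we prove in Section~\ref{sec:solve}.

\begin{lemma}\label{lem:descent}
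Suppose $Z>0$, and suppose a subroutine returns an accurate vector at any given point of $\Omega$. With $\poly(\ip p+\ip q+k)$ subroutine calls, oracle calls and other operations, we can list points of $\Omega$ of which at least one satisfies $E_k\le e^{40d/k}Z$.
\end{lemma}

\begin{lemma}\label{lem:surrogate}
There is an explicit rational polynomial $P(\lambda)=\sum_{j=1}^KP_j\lambda^j$, depending only on $k$ and with $|P_j|\le2^{O(k)}$, such that $\hat f_\bu:=\log m_0+\sum_jP_js_j$ satisfies
\[
|\partial_S\hat f_\bu-\partial_Sf_\bu|\le\tfrac15\,\partial_S^2f_\bu
\]
for all $S\subseteq[n]$ at every point of $\Omega$.
\end{lemma}

\subsection{Applications in Counting}
\begin{proof}[Proof of Theorem~\ref{thm:counting}]
Univariate interpolation gives oracles for the homogeneous components, so we may assume that $p,q$ are $d$-homogeneous. The algorithm of \cite[Theorem 1.2]{AO17} approximates $Z$ within a finite factor in time $\poly(\ip p+\ip q)$, and so decides whether $Z=0$. Assume $Z>0$, and let $k$ be the least odd integer with $k\ge41/\eps$.

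By Newton's identities, $E_k$ and $\nabla\hat f_\bu$ can be computed from the $n^{O(k)}$ derivatives of $p,q$ of order at most $K+1$. To compute $\partial^\bkappa p(\by)$ with $|\bkappa|=j$, use univariate interpolation to evaluate the degree $j$ part of $\bv\mapsto p(\by+\bv)$. Its $\bkappa$-th finite difference equals $\partial^\bkappa p(\by)$ and needs at most $2^j$ such evaluations.

By Lemma~\ref{lem:surrogate}, $\nabla\hat f_\bu$ is accurate. Run Lemma~\ref{lem:descent} and output the smallest value of $E_k$ on the list, rounded up by a factor of at most $e^{1/k}$. By \eqref{eq:sandwich} the output lies between $Z$ and $e^{41d/k}Z$.
\end{proof}

The polynomials in the introduction can all be evaluated in polynomial time. So for each fixed $\eps$ we approximate mixed discriminants within $e^{\eps n}$; the classical deterministic factor is $e^n$ \cite{GS02}. We also approximate $\sum_{|S|=d}\det(L_{S,S})\det(L'_{S,S})$, and the number of common bases of two regular matroids of rank $d$, within $e^{\eps d}$. For these two problems \cite{AO17} gives $e^d$.

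\subsection{Application to the Permanent}
For the permanent we avoid listing all derivatives. Consider a graph on $2n$ vertices with edge weights $W_e\ge0$. For a set $T$ of vertices let $M_T(x)=\sum_\mu x^{|\mu|}\prod_{e\in\mu}W_e$, where $\mu$ ranges over the matchings that avoid $T$. Write $M_\emptyset(x)=\prod_a(1+x\lambda_a)$ and $s_j=\sum_a\lambda_a^j$.

\begin{claim}\label{claim:moments}
Suppose the weights at each vertex sum to at most $1$, and let $0<\xi\le1$. All derivatives $\partial s_j/\partial W_e$ with $j\le K$ can be computed deterministically to additive error $2^{O(K)}\xi$, in time polynomial in $2^K$, $1/\xi$ and the input length.
\end{claim}

We first show how the claim is used.

\begin{proof}[Proof of Theorem~\ref{thm:permanent}]
It suffices to obtain the factor $e^{43n/k}$ for odd $k\ge3$. A matching algorithm decides whether $\per(A)=0$, so assume it is positive. Let $p(\by)=\prod_i(A\by)_i$ and $q(\bz)=z_1\cdots z_n$. Then $\ip p+\ip q\le\poly(b)$. The ratio $m_j/m_0$ is the total weight of the matchings of size $j$ in the bipartite graph with weights
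\[
W_{il}=\frac{A_{il}}{(A\by)_i\,z_l}=\frac1{u_l}\cdot\frac{A_{il}y_l}{(A\by)_i}.
\]
So the two definitions of $s_j$ agree. The constraints of $\Omega$ say that the column sums of $W$ are at most $1$ and that $\bu\ge\bone$. The latter bounds the row sums by $1$, so the claim applies.

Let $\bg$ be obtained from the chain rule expression for $\nabla\hat f_\bu$ by substituting the approximations of $\partial s_j/\partial W_e$. Fix $S$ and put $b_i=\sum_{l\in S}A_{il}y_l/(A\by)_i$. Then $\partial_SW_{il}=W_{il}((\bone_S)_l-b_i)$, so $\sum_l|\partial_SW_{il}|\le2b_i(1-b_i)$. Therefore
\[
|\ip{\bg,\bone_S}-\partial_S\hat f_\bu|\le2^{O(k)}\xi\sum_ib_i(1-b_i).
\]
On the other hand,
\[
G_\eta(\by,\bu/\by)=\sum_\mu\eta^{n-|\mu|}\prod_{il\in\mu}A_{il}\prod_{i\text{ unmatched}}(A\by)_i\prod_{l\text{ unmatched}}\frac{u_l}{y_l}.
\]
Expand the products and pick a term with probability proportional to its value. Then $\partial_S^2f_\bu$ is the variance of its total degree in the variables $y_l$, $l\in S$. Given $\mu$, this variance is the sum of $b_i(1-b_i)$ over the unmatched rows. Deleting the edge at row $i$ shows that the matchings covering $i$ weigh at most $\sum_lW_{il}/\eta\le1/\eta$ times those missing $i$. Hence
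\[
\partial_S^2f_\bu\ge\frac\eta{1+\eta}\sum_ib_i(1-b_i).
\]
Take $\xi=2^{-ck}/n$ for a large constant $c$. Then $|\ip{\bg,\bone_S}-\partial_S\hat f_\bu|\le\frac1{10}\partial_S^2f_\bu$, so $\bg$ is accurate by Lemma~\ref{lem:surrogate}.

Euler's identity $js_j=\sum_eW_e\,\partial s_j/\partial W_e$ gives each $s_j$ to error $2^{O(k)}n\xi$. The coefficients of $\phi_k$, and hence those of $L_k$, are at most $2^{O(k)}$ in absolute value, because $\phi_k$ is bounded by $1$ on $[0,8]$. So we can compute an upper bound on $E_k$ that is within a factor of $e^{3/k}$. We output the smallest such bound on the list from Lemma~\ref{lem:descent}. As that proof shows, the listed points are rational of polynomial bit length.
\end{proof}

The proof of the claim compresses the usual recursion for matchings. The idea of keeping a small weighted family that answers all disjointness queries comes from parameterized counting; see Lokshtanov, Saurabh, and Zehavi \cite{LSZ21}.

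\begin{proof}[Proof of Claim~\ref{claim:moments}]
For $v\notin T$ define $c_j(v,T)$ by $M_{T\cup\{v\}}(x)/M_T(x)=\sum_jc_j(v,T)(-x)^j$. For $v\in T$ put $c_j(v,T)=0$. The identity $M_T=M_{T\cup\{v\}}+x\sum_{v'\notin T}W_{vv'}M_{T\cup\{v,v'\}}$ gives, for $j\ge1$,
\begin{equation}\label{eq:rec}
c_j(v,T)=\sum_{a+a'=j-1}c_a(v,T)\sum_{v'}W_{vv'}\,c_{a'}(v',T\cup\{v\}).
\end{equation}
So $0\le c_j\le N_j\le4^j$, where $N_j$ is the $j$-th Catalan number. Differentiating $\log M_\emptyset(x)=-\sum_j(-x)^js_j/j$ gives
\[
\frac{\partial s_j}{\partial W_{vv'}}=j\sum_{a+a'=j-1}c_a(v,\emptyset)\,c_{a'}(v',\{v\}).
\]
It is thus enough to construct functions $\tilde c_j(v,\cdot)$ with
\begin{equation}\label{eq:err}
|\tilde c_j(v,T)-c_j(v,T)|\le\big((1+\xi)^{2j}-1\big)N_j\qquad\text{whenever }|T|\le K-j.
\end{equation}

Let $\chi_B(T)$ be $1$ if $B\cap T=\emptyset$ and $0$ otherwise. We store $\tilde c_j(v,\cdot)$ as a nonnegative combination of functions $\chi_B$ with $|B|\le j+1$, starting from $\tilde c_0(v,\cdot)=\chi_{\{v\}}$. We have $\chi_B\chi_{B'}=\chi_{B\cup B'}$. Also, $\chi_B(T\cup\{v\})$ is $0$ if $v\in B$ and is $\chi_B(T)$ otherwise. So substituting the stored functions into \eqref{eq:rec} gives a combination $\sum_B\omega_B\chi_B$ of the required form. By induction, its error is at most $((1+\xi)^{2j-2}-1)N_j$ when $|T|\le K-j$. It remains to reduce the number of terms.

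Almost independent sample spaces \cite{NN93} give, in time $\poly(n,2^K,1/\xi)$, a multiset $\cH$ of vertex sets with the following property. If $|B|+|T|\le K+1$ and $H\in\cH$ is uniform, then
\[
2^{|B|+|T|}\,\mathbb P[B\subseteq H,\ T\cap H=\emptyset]\in(1\pm\xi/3)\,\chi_B(T).
\]
Consider the vector $\big(\sum_{B\subseteq H}2^{|B|}\omega_B\big)_{H\in\cH}$. By computing a basic solution of a linear program, we find weights $\omega'_B\ge0$ that give the same vector, with at most $|\cH|$ of them nonzero. Multiply the $H$-th entry by $2^{|T|}\chi_H(T)$ and average over $H$. This shows that $\sum_B\omega'_B\chi_B(T)\in(1\pm\xi)\sum_B\omega_B\chi_B(T)$. Finally, round each weight down to a multiple of $\xi/|\cH|$, which keeps bit lengths bounded, and call the result $\tilde c_j(v,\cdot)$. The last two steps add an error of at most $2\xi(1+\xi)^{2j-2}N_j$, so \eqref{eq:err} holds.

There are $O(nK)$ functions, and each has $O(nK|\cH|^2)$ terms before compression. This gives the running time.
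\end{proof}

\subsection{Solving the Program}\label{sec:solve}
We first show that an accurate vector is an exact subgradient with respect to integer displacements. The decomposition into level sets used here is standard for L-convex functions \cite{Mur03}.

\begin{claim}\label{claim:subgradient}
If $\bg$ is accurate at $(e^\bw,\bu e^{-\bw})$, then $\ip{\bg,\bv}\le f_\bu(\bw+\bv)-f_\bu(\bw)$ for all $\bv\in\Z^n$. Moreover, for all $\bw^*\in\R^n$,
\begin{equation}\label{eq:subgradient}
\ip{\bg,\bw^*-\bw}\le\log G_{e\eta}(e^{\bw^*},\bu e^{-\bw^*})-f_\bu(\bw).
\end{equation}
\end{claim}
\begin{proof}
Write $f=f_\bu$ and $\Delta(\bv)=f(\bw+\bv)-f(\bw)-\ip{\nabla f(\bw),\bv}$. By \eqref{eq:scale}, $f$ is constant in direction $\bone$. Taking $S=[n]$ in \eqref{eq:accurate} gives $\ip{\bg,\bone}=0$. So we may assume $\bv\ge0$.

We have $f(\bw)=\log h_\bu(e^\bw)-d|\bw|$. By Lemma~\ref{lem:G}, $f(\bw+t\bone_S)$ is an affine function of $t$ plus a sum of terms $\log(e^t+r)$ with $r\ge0$. Hence its second derivative $V(t)$ satisfies $|V'|\le V$, and
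\begin{equation}\label{eq:onecut}
\Delta(\bone_S)\ge V(0)\int_0^1(1-t)e^{-t}\,dt=\frac{V(0)}e\ge\ip{\bg-\nabla f(\bw),\bone_S}.
\end{equation}
The Hessian of $f$ has zero row sums, and by Lemma~\ref{lem:signs} its off-diagonal entries are nonpositive. So at every point
\[
\partial_\ba\partial_\bb f=\sum_{i<j}|\partial_i\partial_jf|\,(a_i-a_j)(b_i-b_j).
\]
If $\ba$ and $\bb$ are similarly ordered, this is nonnegative, and integrating gives $\Delta(\ba+\bb)\ge\Delta(\ba)+\Delta(\bb)$. Write $\bv=\sum_{r\ge1}\bone_{S_r}$ with $S_r=\{i:v_i\ge r\}$. Then $\Delta(\bv)\ge\sum_r\Delta(\bone_{S_r})\ge\ip{\bg-\nabla f(\bw),\bv}$ by \eqref{eq:onecut}. This is the first assertion.

For the second, let $t$ be uniform in $[0,1)$ and put $\bv=\lfloor\bw^*-\bw+t\bone\rfloor$, whose mean is $\bw^*-\bw$. We have $\bw^*-\bone\le\bw+\bv-t\bone\le\bw^*$. Since $G_\eta$ has nonnegative coefficients,
\[
f(\bw+\bv)=f(\bw+\bv-t\bone)\le\log G_\eta(e^{\bw^*},e\cdot\bu e^{-\bw^*})=\log G_{e\eta}(e^{\bw^*},\bu e^{-\bw^*}).
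\]
Now average the first assertion over $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
Start from $\bw=0$ and repeat the following round. Put $\by=e^\bw$. Use Lemma~\ref{lem:partner} to find $\bz$ with $(\by,\bz)\in\Omega$ and $\bu=\by\bz$ in the set $\cU$ of \eqref{eq:U}, and add $(\by,\bz)$ to the list. Compute an accurate $\bg$, and replace $\bw$ by $\bw-\beta\bg$, where $\beta=1/(4nd^4k)$.

Apply Theorem~\ref{thm:minimax} with $e\eta$ in place of $\eta$ and with $\eps=1/k$. Since $4\sqrt{32e}<38$, there is $\bw^*$ with $\|\bw^*\|_\infty\le R=\poly(\ip p+\ip q+k)$ and
\[
\log G_{e\eta}(e^{\bw^*},\bu e^{-\bw^*})\le\log Z+39d/k\qquad\text{for all }\bu\in\cU.
\]
Thus the same $\bw^*$ serves in every round, although $\bu$ changes.

Suppose that $E_k(\by,\bz)>e^{40d/k}Z$ in some round. By \eqref{eq:sandwich}, $f_\bu(\bw)\ge\log E_k$, so \eqref{eq:subgradient} gives $\ip{\bg,\bw^*-\bw}\le-1/k$. The numbers $\partial_if_\bu$ and $\partial_i^2f_\bu$ are the mean and variance of a random exponent in $[-d,d]$. So $|g_i|\le2d^2$ by \eqref{eq:accurate}. Hence $\|\bw-\bw^*\|_2^2$ drops by at least $2\beta/k-4nd^4\beta^2=\beta/k$.

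After each step we perturb $\bw$ by an inverse polynomial amount, so that $e^\bw$ is rational of polynomial bit length. This is possible because each step has length at most $1$, and for a small enough perturbation the drop is still at least $\beta/(2k)$. Initially $\|\bw-\bw^*\|_2^2\le nR^2$. So one of the first $\lceil2nR^2k/\beta\rceil+1$ rounds has $E_k\le e^{40d/k}Z$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:surrogate}]
We define $P$, express the error and the second derivative through one determinantal representation, and compare the two.

\medskip\noindent\textbf{The polynomial.} As $k$ is odd, $\rho(c)=\sin(k\arcsin(c/k))/c$ is an even rational polynomial of degree $k-1$. For $|c|\le k/2$ we have $|\rho|\le\min\{1,1/|c|\}$ and $|(c\rho)'|\le2$. Hence $\rho^2\le2/(1+c^2)$ and $|c\rho'|\le3$. The coefficients of $\rho$ as a polynomial in $c^2$ alternate in sign, so $\rho(\ii)\ge1+(k^2-1)/(6k^2)\ge31/27$. Define
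\[
r(\eta c^2)=\big(\rho(c)/\rho(\ii)\big)^{60},\qquad P(\lambda)=\int_0^\lambda\frac{1-r(t)}{\eta+t}\,dt.
\]
Since $r(-\eta)=1$, $P$ is a polynomial of degree $30(k-1)$. The interval $0\le\eta c^2\le8$ corresponds to $|c|\le k/2$. So $|P'|\le2/\eta$ on $[0,8]$, and the coefficients of $P$ are at most $2^{O(k)}$ in absolute value. Put $\gamma(c)=c\,r(\eta c^2)$ and $\delta=1/10$. As $2(1+3\cdot60)(27/31)^{60}<\delta$, the bounds on $\rho$ give
\begin{equation}\label{eq:gamma}
|\gamma(c)|\le\frac\delta{\sqrt{1+c^2}},\qquad|\gamma'(c)|\le\frac\delta{1+c^2}\qquad\text{for }|c|\le k/2.
\end{equation}

\medskip\noindent\textbf{The representation.} Fix $(\by,\bz)\in\Omega$ and $S$, and put $\bsigma=2\bone_S-\bone$. Both $f=f_\bu$ and $\hat f=\hat f_\bu$ are constant in direction $\bone$. So it suffices to prove $|\partial_\bsigma(\hat f-f)|\le\delta\,\partial_\bsigma^2f$. By Lemma~\ref{lem:G},
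\[
(a,b)\mapsto G_\eta\big((a\bone_S+b\bone_{S^c})\by,\ -(b\bone_S+a\bone_{S^c})\bz\big)
\]
is real stable of degree $2d$. By Theorem~\ref{thm:HV} and a congruence, it is a constant multiple of $\det(aA+bB-C)$, where $A,B\succeq0$, $A+B=I$ and $C$ is real symmetric. Let $J=A-B$, so $\|J\|\le1$. Substituting $a=\ii se^\tau$ and $b=\ii se^{-\tau}$, and using \eqref{eq:scale}, we get
\begin{equation}\label{eq:det}
G_{\eta s^2}(e^{\tau\bsigma}\by,e^{-\tau\bsigma}\bz)=\text{const}\cdot\det\big(s(I\cosh\tau+J\sinh\tau)+\ii C\big).
\end{equation}
At $\tau=0$ this shows that each eigenvalue of $\Lambda:=\eta C^2$ is one of the $\lambda_a$. By Theorem~\ref{thm:roots}, $\|C\|\le k/2$. Choose an orthonormal basis in which $C$ is diagonal, with entries $\tan\theta_j$ and $|\theta_j|<\pi/2$.

For $s>0$, take the logarithmic derivative of \eqref{eq:det} at $\tau=0$, and take real parts. With $x=\eta s^2$ this gives
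\[
\partial_\bsigma\log G_x=\tr J-\tr\big(J\Lambda(x+\Lambda)^{-1}\big).
\]
For large $x$ we also have $\log G_x=\log m_0+d\log x-\sum_{j\ge1}(-x)^{-j}s_j/j$. Comparing coefficients yields $\partial_\bsigma\log m_0=\tr J$ and $\partial_\bsigma s_j=-j\tr(J\Lambda^j)$. So $\partial_\bsigma\hat f=\tr J-\tr(J\Lambda P'(\Lambda))$, and
\begin{equation}\label{eq:first}
\partial_\bsigma(\hat f-f)=\tr(JXY),\qquad X:=C(I+C^2)^{-1},\quad Y:=\gamma(C).
\end{equation}
The diagonal entries of $(I+\ii C)^{-1}$ are $e^{-\ii\theta_j}\cos\theta_j$. So the second logarithmic derivative of \eqref{eq:det} at $s=1$, $\tau=0$ is
\[
\partial_\bsigma^2f=\sum_j\cos^2\theta_j-\sum_{j,l}J_{jl}^2\cos\theta_j\cos\theta_l\cos(\theta_j+\theta_l).
\]
Let $Q=I-J^2\succeq0$. The identity $\cos^2\theta+\cos^2\theta'-2\cos\theta\cos\theta'\cos(\theta+\theta')=\sin^2(\theta+\theta')$ turns this into
\begin{equation}\label{eq:second}
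\partial_\bsigma^2f=V_1+V_2,\qquad V_1:=\sum_jQ_{jj}\cos^2\theta_j,\quad V_2:=\frac12\sum_{j,l}J_{jl}^2\sin^2(\theta_j+\theta_l).
\end{equation}

\medskip\noindent\textbf{The comparison.} The matrices $J,X,Y$ are symmetric and $XY=YX$. Expanding and using $J^2=I-Q$ gives
\begin{equation}\label{eq:trace}
4\tr(JXY)=\tr\big(J(JX+XJ)(JY+YJ)\big)+3\tr(QXJY)+\tr(QJXY).
\end{equation}
We have $|X_{jj}|\le\cos\theta_j$, and $|Y_{jj}|\le\delta\cos\theta_j$ by \eqref{eq:gamma}. Since $Q^{1/2}$ commutes with $J$, each of the last two traces is at most $\|Q^{1/2}X\|_F\|YQ^{1/2}\|_F\le\delta V_1$ in absolute value.

For the first trace on the right, note that $X_{jj}+X_{ll}=\sin(\theta_j+\theta_l)\cos(\theta_j-\theta_l)$. So $\|JX+XJ\|_F^2\le2V_2$. By \eqref{eq:gamma}, the odd function $\theta\mapsto\gamma(\tan\theta)$ is $\delta$-Lipschitz and bounded by $\delta(\pi/2-|\theta|)$ on the range $|\tan\theta|\le k/2$. Therefore
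\[
|Y_{jj}+Y_{ll}|\le\delta\min\{|\theta_j+\theta_l|,\ \pi-|\theta_j+\theta_l|\}\le2\delta\,|\sin(\theta_j+\theta_l)|,
\]
and $\|JY+YJ\|_F^2\le8\delta^2V_2$. So this trace is at most $4\delta V_2$ in absolute value. Now \eqref{eq:trace} gives $|\tr(JXY)|\le\delta(V_1+V_2)$. By \eqref{eq:first} and \eqref{eq:second}, this is what we needed.
\end{proof}

\section{The Lower Bound}\label{sec:lower}
Here we prove the left side of \eqref{eq:main}. We apply Theorem~\ref{thm:bistable} to $G_\eta$ in place of $p(\by)q(\bz)$, and the loss shrinks with $\eta$. Let
\begin{equation}\label{eq:U}
\cU:=\{\bu\in\R^n:\ \bu\ge(d/n)\bone,\ |\bu|=4d\}.
\end{equation}

\begin{theorem}\label{thm:minimax}
For every $\eta>0$,
\[
\inf_{\bw\in\R^n}\max_{\bu\in\cU}G_\eta(e^\bw,\bu e^{-\bw})\le e^{4d\sqrt\eta}Z.
\]
If $Z>0$ and $0<\eps\le1$, then the maximum is at most $(1+\eps)e^{4d\sqrt\eta}Z$ at some $\bw$ with $\|\bw\|_\infty\le R$, where $R=\poly(\ip p+\ip q+|\log\eta|+\log(1/\eps))$.
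\end{theorem}

\begin{lemma}\label{lem:partner}
For every $\by>0$ there is $\bz$ with $(\by,\bz)\in\Omega$ and $\by\bz\in\cU$. It can be found with $\poly(n+d)$ oracle calls and operations.
\end{lemma}

These two statements imply the lower bound. Indeed, let $\eta=22/k^2$. For every $\by>0$, Lemma~\ref{lem:partner} and \eqref{eq:sandwich} give $\cpc_k(p,q)\le\max_{\bu\in\cU}G_\eta(\by,\bu/\by)$. Now apply Theorem~\ref{thm:minimax} and note that $4\sqrt{22}<19$.

\begin{proof}[Proof of Theorem~\ref{thm:minimax}]
Let $s=2\sqrt\eta$. Since $D^{d-j}m_j/(d-j)!=\binom djZ$,
\[
\sum_\bkappa\bkappa!\,C_{G_s}(\bkappa,\bkappa)=(e^DG_s)(0,0)=(1+s)^dZ\le e^{sd}Z.
\]
Fix $\bu\in\cU$ and put $\bv=\eta\bu/s$, so that $|\bv|=sd$. We have $(e\bv/\balpha)^\balpha\le e^{|\bv|}$ for every $\balpha\ge0$. So Theorem~\ref{thm:bistable} gives
\[
\inf_{\by,\bz>0}G_s(\by,\bz)\Big(\frac\bv{\by\bz}\Big)^\balpha\le e^{2sd}Z.
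\]
The function on the left is log-linear in $\balpha$ and log-convex in $(\log\by,\log\bz)$. By Theorem~\ref{thm:sion} with $\balpha\in[0,d]^n$,
\[
\inf_{\by,\bz>0}G_s(\by,\bz)\prod_i\max\Big\{1,\frac{v_i}{y_iz_i}\Big\}^d\le e^{2sd}Z.
\]
The polynomial $G_s$ has nonnegative coefficients and degree at most $d$ in each $z_i$. Hence the last function is at least $G_s(\by,\bv/\by)=G_\eta(\by,\bu/\by)$. We conclude that
\begin{equation}\label{eq:fixedu}
\inf_\bw G_\eta(e^\bw,\bu e^{-\bw})\le e^{4d\sqrt\eta}Z\qquad\text{for each }\bu\in\cU.
\end{equation}
The function in \eqref{eq:fixedu} is log-convex in $\bw$. It is log-concave in $\bu$ by Fact~\ref{fact:closure}, because $G_\eta(\by,\cdot)$ is real stable for fixed $\by>0$. Applying Theorem~\ref{thm:sion} again proves the first assertion.

For the second, the function in \eqref{eq:fixedu} equals $h_\bu(\by)/\by^{d\bone}$, and $C_{h_\bu}(d\bone)\ge Z>0$. Since $d/n\le u_i\le4d$, we have $\ip{h_\bu}\le\poly(\ip p+\ip q+|\log\eta|)$ uniformly on $\cU$. By Lemma~\ref{lem:box}, we may restrict \eqref{eq:fixedu} to $\|\bw\|_\infty\le R$ at the cost of a factor $1+\eps$. Now apply Theorem~\ref{thm:sion} on this box.
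\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:partner}]
We use coordinate ascent in the style of Khachiyan \cite{Kha96} on the simplex $\{\bx\ge0:\ip{\bx,\by}=d\}$. Start from $x_i=d/(ny_i)$. While some $i$ has $\partial_i\log q(\bx)>2y_i$, increase $x_i$ by $1/y_i$ and then multiply $\bx$ by $d/(d+1)$. The first move multiplies $q$ by at least $3$, because its coefficients are nonnegative. The second divides it by at most $e$. On the simplex, $q$ is at most $n^d$ times its starting value. So the process stops after $O(d\log n)$ steps.

At the end $\nabla\log q(2\bx)\le\by$. Put $z_i=2x_i+\partial_i\log p(\by)+d/(ny_i)$. By Lemma~\ref{lem:signs}, $\nabla\log q$ is nonincreasing in each variable, so $(\by,\bz)\in\Omega$. By Euler's identity $\ip{\by,\bz}=2d+d+d$, so $\by\bz\in\cU$.
\end{proof}

\paragraph{Tightness.} Let $n=1$ and $p=q=z^d$. Then $\Omega=\{yz\ge d\}$, and $G_\eta/d!$ is the Laguerre polynomial of degree $d$ evaluated at $-\eta yz$. The $a$-th smallest zero of that polynomial is $O(a^2/d)$ \cite[Theorem 6.31.3]{Sze75}. So $\lambda_a=O(a^2/d^2)$ throughout $\Omega$. When $d/k$ is large, at least a constant multiple of $d/k$ of the $\lambda_a$ are therefore below $1/k^2$. Since $\phi_k\ge4/\pi^2$ on $[0,8/k^2]$, each of them has $L_k(\lambda_a)-\log\lambda_a\ge(4/\pi^2)\log8$. Hence $\cpc_k\ge e^{cd/k}Z$ for an absolute constant $c>0$.

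\section{The Upper Bound}\label{sec:upper}
It remains to bound the $\lambda_a$ on $\Omega$. This gives \eqref{eq:sandwich}, and with it the right side of \eqref{eq:main}. For matching polynomials such a bound is due to Heilmann and Lieb \cite{HL72}. Our proof is a continuous version of the barrier argument of Marcus, Spielman, and Srivastava \cite{MSS15}.

\begin{theorem}\label{thm:roots}
If $(\by,\bz)\in\Omega$, then $\lambda_a\le8$ for all $a$.
\end{theorem}
\begin{proof}
Multiplying $(\by,\bz)$ by $1+\eps$ makes the constraints of $\Omega$ strict and divides each $\lambda_a$ by $(1+\eps)^2$. So we may assume that the constraints are strict. Keep $(\by,\bz)$ fixed, and follow the polynomial $H_t$ of Lemma~\ref{lem:G} along the path $\bx(t)=(1+2t)(\by,\bz)$. By \eqref{eq:G},
\begin{equation}\label{eq:ray}
H_t(r\by,r\bz)=p(\by)q(\bz)\prod_a(r^2-t\lambda_a).
\end{equation}
Suppose $\max_a\lambda_a\ge8$. Then there is a first time $T\in(0,1/2]$ with $(1+2T)^2=T\max_a\lambda_a$, and $H_T(\bx(T))=0$. For $t<T$, \eqref{eq:ray} is positive for all $r\ge1+2t$. The top degree part of $H_t$ is $m_0$, so Lemma~\ref{lem:signs} applies to $H_t$ at $\bx(t)$.

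Write $\ell=\log H_t$. Subscripts $i$ and $i'$ denote derivatives in the $i$-th variable of the first and of the second group, evaluated at $\bx(t)$. Since $\partial_tH_t=-DH_t$,
\begin{equation}\label{eq:flow}
\partial_t\ell=-\sum_i(\ell_i\ell_{i'}+\ell_{ii'}).
\end{equation}
We claim that for all $t<T$ and all $i$,
\begin{equation}\label{eq:barrier}
\ell_i<z_i,\qquad\ell_{i'}<y_i.
\end{equation}
This holds at $t=0$. So it suffices to show that, as long as \eqref{eq:barrier} holds, each of the $2n$ first derivatives $\ell_b$ is nonincreasing along the path.

Let $\ba$ be $y_i$ times the unit vector in coordinate $i$, and let $\ba'$ be $z_i$ times the unit vector in coordinate $i'$. By \eqref{eq:barrier}, both $\partial_\ba\ell$ and $\partial_{\ba'}\ell$ are at most $y_iz_i$. Lemma~\ref{lem:signs} gives
\[
0\le\partial_{\ba+\ba'}^2\ell_b=\partial_\ba^2\ell_b+\partial_{\ba'}^2\ell_b+2y_iz_i\ell_{ii'b}
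\le2y_iz_i\,(\ell_{ii'b}-y_i\ell_{ib}-z_i\ell_{i'b}).
\]
Differentiate \eqref{eq:flow}, and use this inequality together with \eqref{eq:barrier} and $\ell_{ib},\ell_{i'b}\le0$. We get
\[
\partial_t\ell_b=-\sum_i(\ell_{ib}\ell_{i'}+\ell_i\ell_{i'b}+\ell_{ii'b})\le-2\sum_i(y_i\ell_{ib}+z_i\ell_{i'b}).
\]
The motion of $\bx(t)$ adds exactly $2\sum_i(y_i\ell_{ib}+z_i\ell_{i'b})$. So the total derivative of $\ell_b$ is nonpositive, which proves \eqref{eq:barrier}.

Finally, by \eqref{eq:flow}, \eqref{eq:barrier} and Lemma~\ref{lem:signs}, for $t<T$,
\[
\frac d{dt}\log H_t(\bx(t))=\sum_i(2y_i\ell_i+2z_i\ell_{i'}-\ell_i\ell_{i'}-\ell_{ii'})\ge0.
\]
Hence $H_T(\bx(T))\ge p(\by)q(\bz)>0$, a contradiction.
\end{proof}

\begin{thebibliography}{KLM26}\small
\bibitem[Ana26]{Ana26} N. Anari. Beyond the Bethe approximation of the permanent. arXiv:2608.28031, 2026.
\bibitem[AO17]{AO17} N. Anari and S. Oveis Gharan. A generalization of permanent inequalities and applications in counting and optimization. In \emph{STOC}, 2017.
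\bibitem[AOV21]{AOV21} N. Anari, S. Oveis Gharan, and C. Vinzant. Log-concave polynomials, I: entropy and a deterministic approximation algorithm for counting bases of matroids. \emph{Duke Math. J.}, 2021.
\bibitem[Bar18]{Bar18} A. Barvinok. Approximating real-rooted and stable polynomials, with combinatorial applications. arXiv preprint, 2018.
\bibitem[BB10]{BB10} J. Borcea and P. Br\"and\'en. Multivariate P\'olya--Schur classification problems in the Weyl algebra. \emph{Proc. London Math. Soc.}, 2010.
\bibitem[BBL09]{BBL09} J. Borcea, P. Br\"and\'en, and T. Liggett. Negative dependence and the geometry of polynomials. \emph{J. Amer. Math. Soc.}, 2009.
\bibitem[CL26]{CL26} X. Chen and K. Liu. An FPRAS for counting common bases of two matroids. arXiv:2610.06724, 2026.
\bibitem[Csi17]{Csi17} P. Csikv\'ari. Lower matching conjecture, and a new proof of Schrijver's and Gurvits's theorems. \emph{J. Eur. Math. Soc.}, 2017.
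\bibitem[DJ26]{DJ26} D. Dong and V. Jain. A deterministic $(1+\varepsilon)^n$ approximation for the permanent of a nonnegative matrix. arXiv:2609.11049, 2026.
\bibitem[GK10]{GK10} D. Gamarnik and D. Katz. A deterministic approximation algorithm for computing the permanent of a 0,1 matrix. \emph{J. Comput. System Sci.}, 2010.
\bibitem[GL21]{GL21} L. Gurvits and J. Leake. Counting matchings via capacity-preserving operators. \emph{Combin. Probab. Comput.}, 2021.
\bibitem[GS02]{GS02} L. Gurvits and A. Samorodnitsky. A deterministic algorithm for approximating the mixed discriminant and mixed volume, and a combinatorial corollary. \emph{Discrete Comput. Geom.}, 2002.
\bibitem[Gur06]{Gur06} L. Gurvits. Hyperbolic polynomials approach to van der Waerden/Schrijver--Valiant like conjectures. In \emph{STOC}, 2006.
\bibitem[HL72]{HL72} O. Heilmann and E. Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.}, 1972.
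\bibitem[Kha96]{Kha96} L. Khachiyan. Rounding of polytopes in the real number model of computation. \emph{Math. Oper. Res.}, 1996.
\bibitem[KLM26]{KLM26} S. Kudria, J. Luo, and M. Majid. Subexponential approximation of the permanent in deterministic polynomial time. arXiv:2609.10516, 2026.
\bibitem[LSZ21]{LSZ21} D. Lokshtanov, S. Saurabh, and M. Zehavi. Efficient computation of representative weight functions with applications to parameterized counting. In \emph{SODA}, 2021.
\bibitem[MSS15]{MSS15} A. Marcus, D. Spielman, and N. Srivastava. Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem. \emph{Ann. of Math.}, 2015.
\bibitem[Mur03]{Mur03} K. Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.
\bibitem[NN93]{NN93} J. Naor and M. Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.}, 1993.
\bibitem[NP26]{NP26} I. Narang and W. Perkins. Structural corrections to the Bethe approximation of the permanent. arXiv:2608.31061, 2026.
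\bibitem[Ope26]{Ope26} OpenAI. Approximate counting of common bases of two matroids. Preprint, github.com/openai/math, 2026.
\bibitem[Sio58]{Sio58} M. Sion. On general minimax theorems. \emph{Pacific J. Math.}, 1958.
\bibitem[SV17]{SV17} D. Straszak and N. Vishnoi. Real stable polynomials and matroids: optimization and counting. In \emph{STOC}, 2017.
\bibitem[Sze75]{Sze75} G. Szeg\H{o}. \emph{Orthogonal Polynomials}. AMS, fourth edition, 1975.
\end{thebibliography}
\end{document}
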